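\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\LE}{\mathsf{LE}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bydef}{\equiv}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\sB}{\mathsf B}
\newcommand{\sS}{\mathsf S}
\newcommand{\mk}{{\bullet}}
\newcommand{\dq}{\frac{dq}{(2\pi)^d}}
\DeclareMathOperator{\diam}{diam}

\title[The $\eps$-expansion for loop-erased random walk]{The $\eps$-expansion for long-range loop-erased random walk, to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

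\begin{abstract}
  Physicists compute the fractal dimension of loop-erased random walk
  from the $\eps$-expansion of $\varphi^4$ theory with $n=-2$
  components. We prove that this expansion is correct to all orders
  for walks on $\Z^d$, $d=1,2,3$, whose step distribution decays like
  $|x|^{-d-\sigma}$ with $\sigma=(d+\eps)/2$. That is, the series
  produced by the field theory is an asymptotic expansion of both the
  upper and the lower growth exponent. We evaluate the series through
  second order. The proof shows that the correlation functions of
  loop-erased random walk solve Polchinski's equation, and controls the
  remainder of perturbation theory by intersection estimates for random
  walks.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Erasing the loops of a random walk as soon as they form leaves a
self-avoiding path, the \emph{loop-erased random walk}. Its basic
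exponent is the growth exponent, or fractal dimension, $d_f$: if the
walk runs until it leaves a ball of radius $R$, then about $R^{d_f}$
vertices survive. For nearest-neighbour walks $d_f=\frac54$ in two
dimensions~\cite{Kenyon} and $d_f=2$ in four and more
dimensions~\cite{Lawler}. In three dimensions $d_f$ exists and is the
Hausdorff dimension of the scaling limit~\cite{ShiraishiG,ShiraishiH}.
Its value is unknown. Lawler~\cite{Lawler} proved that
$d_f\le\frac53$, and Cai~\cite{Cai} recently proved that
$d_f\ge\frac32$.

Field theory gives a far more precise answer. According
to~\cite{FLW,WF}, in dimension $4-\eps$ the number $d_f$ is the exponent
of a traceless quadratic perturbation of $\varphi^4$ theory with $n=-2$
components, so that
\begin{equation}
  \label{eq:physics}
  d_f=2-\frac{\eps}{3}-\frac{\eps^2}{9}+\cdots.
\end{equation}
Resumming six terms at $\eps=1$ gives $1.624$~\cite{KW}, in agreement
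with simulations~\cite{Wilson}. The argument has two steps. The first
expresses loop-erased random walk as an observable of a spin system. This
was made rigorous by Helmuth and Shapira~\cite{HS}, see also~\cite{SW}.
The second computes the exponent by perturbation theory at a non-Gaussian
fixed point of the renormalization group. Helmuth and Shapira raised the
problem of proving a result of this kind.

Here we carry out the second step in the standard setting in which
$\eps$ is a true small parameter~\cite{FMN}. The dimension is an integer
$d\in\{1,2,3\}$, and the walk has long-range steps. Let
$J\colon\Z^d\to[0,\infty)$ satisfy
\begin{equation}
  \label{eq:J}
  J(0)=0,\qquad J(x)=J(-x),\qquad
  \lim_{|x|\to\infty}|x|^{d+\sigma}J(x)=1,
\end{equation}
and let $X$ be the random walk from $0$ with step distribution
proportional to $J$. The upper critical dimension is $2\sigma$, and we
take $\sigma=(d+\eps)/2$. Let $\tau_R$ be the exit time of the ball
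$B_R(0)=\{|x|<R\}$, and let $M_R$ be the expected number of vertices of
the loop-erasure of $(X_i)_{i<\tau_R}$. The lower and upper growth
exponents are
\begin{equation*}
  \underline d_f\bydef\liminf_{R\to\infty}\frac{\log M_R}{\log R},
  \qquad
  \overline d_f\bydef\limsup_{R\to\infty}\frac{\log M_R}{\log R}.
\end{equation*}
The field theory predicts a series $\sigma+\sum_{j\ge1}c_j\eps^j$. Its
coefficients are defined by Feynman diagrams in Section~\ref{sec:field}.

\begin{theorem}
  \label{thm:informal}
  Let $d\in\{1,2,3\}$. For every $N$ there is a constant $C_N$ such
  that, for all $0<\eps\le\frac1{10}$ and all $J$
  satisfying~\eqref{eq:J}, both $d_f=\underline d_f$ and
  $d_f=\overline d_f$ obey
  \begin{equation}
    \label{eq:informal}
    \Big|d_f-\sigma-\sum_{j=1}^Nc_j\eps^j\Big|\le C_N\eps^{N+1}.
  \end{equation}
  In particular, with $\psi=\Gamma'/\Gamma$,
  \begin{equation}
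    \label{eq:informal2}
    d_f=\sigma-\frac\eps3-D_d\frac{\eps^2}{9}+O(\eps^3),\qquad
    D_d\bydef\psi(1)-2\psi(\tfrac d4)+\psi(\tfrac d2).
  \end{equation}
\end{theorem}

Explicitly, $D_1=\pi+4\log2$, $D_2=4\log 2$ and $D_3=2+4\log2-\pi$. The
formal value $D_4=1$ recovers~\eqref{eq:physics}. The theorem is also a
statement about the chiral spin system of~\cite{HS}. Give $B_R(0)$ the
edge weights $J(x-y)$ and the vertex weights $\sum_{y\notin
B_R(0)}J(x-y)$. By~\cite[Theorem~3]{HS}, the summed three-point function
$\sum_{b,c}U'(0,b,c)$ of that system differs from $M_R$ by at most $2$.

For long-range walks the previous bound, proved for $d=3$
in~\cite{Cai}, was $\sigma-\frac\eps2\le\underline d_f\le\overline
d_f\le\sigma$; simulations can be found in~\cite{XPFD}. For long-range
$\varphi^4$ models a non-Gaussian fixed point was constructed
in~\cite{BMS}, and Slade~\cite{Slade} obtained critical exponents to first
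order in $\eps$ for $n\ge0$ at weak coupling. Expansions to all orders
are known for the hierarchical model~\cite{CE} and for a purely fermionic
model, where they converge~\cite{GMRS}. Theorem~\ref{thm:informal}
concerns a Euclidean model with a hard constraint, and has no assumption
of weak coupling or of spread-out steps. It does not reach the
nearest-neighbour walk on $\Z^3$, which corresponds to $\eps=1$.

\section{Precise formulation of the result}
\label{sec:precise}

Throughout, $d\in\{1,2,3\}$, $0<\eps\le\frac1{10}$ and
$\sigma=(d+\eps)/2$. We fix a smooth radial function $\chi$ on $\R^d$
that is non-increasing in $|x|$, equals $1$ for $|x|\le1$, and vanishes
for $|x|\ge2$. Unless we say otherwise, constants do not depend on $\eps$
or $J$. They may depend on $d$, $\chi$, and the order of the expansion,
moment or correlation function under discussion. When a statement holds
\emph{for large $r$}, the threshold may depend on $\eps$ and $J$.

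\subsection{The field theory}
\label{sec:field}

Define a propagator $P$ and its rescalings by
\begin{equation}
  \label{eq:P}
  \frac1{P(p)}\bydef\int_{\R^d}\frac{1-\chi(x)\cos(p\cdot
  x)}{|x|^{d+\sigma}}\,dx,\qquad P_s(p)\bydef e^{\sigma s}P(e^sp).
\end{equation}
Without $\chi$ the integral would be $\lambda_\sigma|p|^\sigma$ for a
constant $\lambda_\sigma\asymp1$. Thus $P_s$ is the long-range propagator
with an infrared cutoff at length $e^s$. We have
\begin{equation}
  \label{eq:Pbounds}
  \frac1{P(p)}=\lambda_\sigma|p|^\sigma+O(1)\asymp(1+|p|)^{\sigma},
  \qquad \sB\bydef\int P(q)^2\dq\asymp\frac1\eps.
\end{equation}
Let $\theta(x)\bydef-|x|^{-d-\sigma}\,x\cdot\nabla\chi(x)$, a smooth
function of compact support. Then $\dot P\bydef\partial_sP_s|_{s=0}=\hat\theta
P^2$. Hence $\dot P$ and each of its derivatives in $\eps$ are Schwartz
functions, uniformly in $\eps\in[0,\frac1{10}]$.

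Consider an $n$-component field $\varphi$ with propagator $P-P_{s_0}$,
where $s_0<0$ is an ultraviolet cutoff, and interaction
$\frac{g_0}{8}\int|\varphi|^4$. In its Feynman diagrams each vertex
carries the factor
\begin{equation}
  \label{eq:vertex}
  -g_0t_{abcd},\qquad
  t_{abcd}\bydef\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}.
\end{equation}
We use two sums of connected amputated diagrams, both at zero external
momenta. The first, $-g(g_0)$, has external indices $1,1,2,2$. The second,
$\zeta(g_0)$, has external indices $1,2$ and one insertion of
$\int\varphi_1\varphi_2$. These are formal power series in $g_0$ whose
coefficients are polynomials in $n$. We set $n=-2$ and then let
$s_0\to-\infty$. Since $g=g_0+O(g_0^2)$ and $\zeta=1+O(g_0)$, we can
define formal power series in $g$ by
\begin{equation}
  \label{eq:RG}
  \beta(g)\bydef\eps g_0\frac{\partial g}{\partial g_0}
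  =\eps g+\sum_{j\ge2}\beta_j(\eps)g^j,\qquad
  \kappa(g)\bydef\eps g_0\frac{\partial\log\zeta}{\partial g_0}
  =\sum_{j\ge1}\kappa_j(\eps)g^j.
\end{equation}
These are the usual beta function and anomalous dimension. The next
proposition expresses perturbative renormalizability. We include a proof
because its construction is needed later.

\begin{prop}
  \label{prop:formal}
  The limits $s_0\to-\infty$ exist. The coefficients $\beta_j$ and
  $\kappa_j$ extend to smooth functions of $\eps\in[0,\frac1{10}]$, and
  $\beta_2(0)<0$.
\end{prop}

Replace $\beta_j$ and $\kappa_j$ by their Taylor series at $\eps=0$. The
equation $\beta(g)/g=0$ then has a unique formal solution
$g_*=O(\eps)$, the Wilson--Fisher fixed point. The
\emph{$\eps$-expansion} consists of the two series
\begin{equation}
  \label{eq:series}
  g_*=\sum_{j\ge1}e_j\eps^j,\qquad\kappa(g_*)=\sum_{j\ge1}c_j\eps^j.
\end{equation}

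\subsection{Loop-erased random walk}
\label{sec:LERW}

A \emph{walk} is a finite sequence $\omega=(\omega_1,\dots,\omega_l)$ in
$\Z^d$, and $|\omega|\bydef l$. A \emph{sub-walk} is a block of
consecutive entries. We write $\LE(\omega)$ for the chronological
loop-erasure. In set-theoretic expressions a walk stands for its range.
In particular, $|\omega-\omega'|$ is the number of $x\in\Z^d$ for which
$\omega$ meets $x+\omega'$.

The probabilistic counterpart of the cutoff in~\eqref{eq:P} is to kill
the walk when it attempts a long step. For $r\ge1$ set
\begin{equation}
  \label{eq:cutoff}
  \Lambda\bydef\sum_xJ(x),\qquad J_r(x)\bydef J(x)\chi(x/r),\qquad
  m_r\bydef\Lambda-\sum_xJ_r(x).
\end{equation}
Attach an independent uniform variable in $[0,1]$ to each step of $X$.
Let $\omega^r$ be the walk $X$ stopped just before the first step $x$
whose variable exceeds $\chi(x/r)$. Thus $\omega^r$ takes a step $x$ with
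probability $J_r(x)/\Lambda$ and is killed with probability
$m_r/\Lambda$. Note that $r^\sigma m_r\to1/P(0)$. With $\omega,\omega'$
independent copies of $\omega^r$, define
\begin{equation}
  \label{eq:Lg}
  L_r\bydef\E|\LE(\omega)|,\qquad
  g_r\bydef r^\eps m_r^2\,\E|\LE(\omega)-\omega'|.
\end{equation}
The quantity $g_r$ measures how likely a walk is to hit a loop-erased
walk at scale $r$. It plays the role of the running coupling constant.

\subsection{Main results}
\label{sec:main}

The first result says that at large scales loop-erased random walk sits
at the Wilson--Fisher fixed point, to every order in $\eps$.

\begin{theorem}
  \label{thm:main}
  For every $N$ there are $\eps_N>0$ and $C_N$ such that, if
  $\eps\le\eps_N$, then for large $r$
  \begin{equation}
    \label{eq:main}
    \Big|g_r-\sum_{j=1}^Ne_j\eps^j\Big|
    +\Big|r\frac{d}{dr}\log(m_rL_r)-\sum_{j=1}^Nc_j\eps^j\Big|
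    \le C_N\eps^{N+1}.
  \end{equation}
\end{theorem}

\begin{theorem}
  \label{thm:two-loop}
  The first two coefficients are $c_1=-\frac13$ and $c_2=-\frac19D_d$.
\end{theorem}

We also need to compare the two ways of stopping the walk.

\begin{prop}
  \label{prop:compare}
  There are constants $b$ and $\eps_0>0$ such that, if $\eps\le\eps_0$,
  then $\frac12L_{2R/b}\le M_R\le2L_{2R}$ for large $R$.
\end{prop}

The proof of Theorem~\ref{thm:main} rests on two observations. First,
differentiating the connected correlation functions of $k$ loop-erased
walks in $r$ gives an exact hierarchy of equations. It is Polchinski's
equation~\cite{Polchinski} at $n=-2$. Second, a loop-erased walk is
contained in a random walk, and two random walks meet at a given large
scale with probability $O(\eps)$. Hence the $k$th function in the
hierarchy is $O(\eps^{k-1})$ at all large scales. This allows us to
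truncate the hierarchy at any order, and it replaces the large field
analysis of constructive renormalization.

Our treatment of the formal series follows the flow equation method
of~\cite{Polchinski,KKS}. The link between flow equations and Mayer
expansions goes back to Brydges and Kennedy~\cite{BK}.
Hutchcroft~\cite{Hutchcroft} combined differentiation in the range of the
interaction with a priori bounds to study long-range percolation.
Cai~\cite{Cai} used walks killed at their first long step for his lower
bound.

Theorem~\ref{thm:informal} shows that the $c_j$ do not depend on $\chi$,
and that $\overline d_f-\underline d_f$ vanishes faster than any power of
$\eps$. We do not prove that the two exponents coincide, and we make no
claim about convergence or Borel summability of the series.

\begin{proof}[Proof of Theorem~\ref{thm:informal}]
  Both exponents lie in $[0,d]$, so by increasing $C_N$ we may assume
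  that $\eps\le\min(\eps_0,\eps_N)$. Integrate~\eqref{eq:main} in $\log
  r$ and use $m_r\asymp r^{-\sigma}$. This shows that every limit point
  of $\log L_r/\log r$ satisfies~\eqref{eq:informal}.
  Proposition~\ref{prop:compare} transfers this to $M_R$, and
  Theorem~\ref{thm:two-loop} gives~\eqref{eq:informal2}.
\end{proof}

Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, along with
Propositions~\ref{prop:formal} and~\ref{prop:compare}.
Section~\ref{sec:two-loop} proves Theorem~\ref{thm:two-loop}.

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

\subsection{The flow equation and its formal solution}
\label{sec:flow}

A \emph{leg} is a pair $\ell=(p,p')$ of momenta in $\R^d$. We consider
real functions $v(A)$ of finite unordered families $A$ of legs whose
momenta sum to zero. At most one leg of $A$ may be \emph{marked}. Write
$v_k$ for the restriction of $v$ to families of $k$ unmarked legs, and
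$v_{k\mk}$ for its restriction to families of $k$ legs, one of them
marked. We always take $v_1=0$, so the components $v_\alpha$ are indexed
by $\alpha\in\{2,3,\dots\}\cup\{1\mk,2\mk,\dots\}$. A component with $k$
legs is a function of $p=(p_1,\dots,p_{2k})$ on the subspace $\sum_ip_i=0$.

Define
\begin{equation}
  \label{eq:N}
  \begin{split}
  \cN(v)(A)\bydef{}&\int\dot P(q)\Big[\sum_{\ell=(p,p')\in A}
  v\big(A\setminus\ell,(p,q),(-q,p')\big)-v\big(A,(q,-q)\big)\Big]\dq\\
  &+\sum_{\ell=(p,p')\in A}\ \sum_{A_1\sqcup A_2=A\setminus\ell}
  \dot P(q)\,v\big(A_1,(p,q)\big)\,v\big(A_2,(-q,p')\big).
  \end{split}
\end{equation}
In the second line $q$ is fixed by conservation of momentum. When $\ell$
is marked, we sum over the two ways of giving the mark to one of $(p,q)$
and $(-q,p')$. The leg $(q,-q)$ is never marked. Set
\begin{equation}
  \label{eq:a}
  \begin{aligned}
  a_k&\bydef(k-1)(d-\sigma)-\sigma,&\qquad\cF_k(v)&\bydef\cN_k(v),\\
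  a_{k\mk}&\bydef(k-1)(d-\sigma),&
  \cF_{k\mk}(v)&\bydef\cN_{k\mk}(v)-\cN_{1\mk}(v)(0)\,v_{k\mk}.
  \end{aligned}
\end{equation}
The \emph{flow equation} is
\begin{equation}
  \label{eq:flow}
  (\partial_s+a_\alpha+p\cdot\nabla)v_\alpha=\cF_\alpha(v).
\end{equation}
The extra term in $\cF_{k\mk}$ preserves the normalization
$v_{1\mk}(0)=1$. We call the indices $2$ and $1\mk$ \emph{marginal}. They
have $a_2=-\eps$ and $a_{1\mk}=0$, while $a_\alpha\ge\frac13$ for all
other $\alpha$.

For a $C^1$ function $f$ of $k$ legs define
\begin{equation}
  \label{eq:norm}
  \|f\|\bydef\sup_p\frac{|f(p)|+|\nabla f(p)|}{w(p)},\qquad
  w(p)\bydef\prod_{i=1}^{2k}(1+|p_i|)^2,
\end{equation}
and let $T_tf(p)\bydef f(e^{-t}p)$ for $t\ge0$.

\begin{lemma}
  \label{lem:norms}
  \begin{enumerate}
  \item On families of $k$ legs, the first line of~\eqref{eq:N} is a
    bounded linear function of $v_{k+1}$, or of $v_{(k+1)\mk}$ in the
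    marked case. The second line is a sum of bounded bilinear functions
    of $(v_{k_1},v_{k_2})$, or of $(v_{k_1\mk},v_{k_2})$, with
    $k_1+k_2=k+1$. It vanishes for marginal indices.
  \item We have $\|T_tf\|\le\|f\|$. Moreover,
    $\|e^{-a_\alpha t}T_tf\|\le Ce^{-t/3}\|f\|$, provided that $f(0)=0$
    if $\alpha$ is marginal.
  \end{enumerate}
\end{lemma}
\begin{proof}
  In every term of~\eqref{eq:N} the weights multiply to
  $w(p)(1+|q|)^4$. Since $\dot P$ is Schwartz and $v_1=0$, this gives (1).

  The bound $\|T_tf\|\le\|f\|$ is clear. It remains to show that
  $\|T_tf\|\le Ce^{-t}\|f\|$ when $f(0)=0$. The gradient gains $e^{-t}$
  by the chain rule. If $|p|\le e^t$, then $|f(e^{-t}p)|\le
  Ce^{-t}|p|\,\|f\|$, and $|p|\le w(p)$. Otherwise some $|p_i|\ge ce^t$,
  and then $w(e^{-t}p)\le Ce^{-t}w(p)$.
\end{proof}

\begin{lemma}
  \label{lem:U}
  Let $\eps\in[0,\frac1{10}]$. There is a unique formal series
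  $U(g)=\sum_{j\ge0}g^jU^{(j)}$, with coefficients of finite norm, such
  that the components with $k$ legs are $O(g^{k-1})$, $U_2(g)(0)=-g$,
  $U_{1\mk}(g)(0)=1$, and
  \begin{equation}
    \label{eq:U}
    \big(\tilde\beta(g)\partial_g+a_\alpha+p\cdot\nabla\big)U_\alpha
    =\cF_\alpha(U),\qquad\tilde\beta(g)\bydef\eps g-\cN_2(U)(0).
  \end{equation}
  The coefficients of $\tilde\beta$ and of
  $\tilde\kappa(g)\bydef\cN_{1\mk}(U)(0)$ are smooth in $\eps$.
\end{lemma}
\begin{proof}
  The coefficient of $g^j$ in~\eqref{eq:U} is the equation
  \begin{equation}
    \label{eq:Uj}
    (j\eps+a_\alpha+p\cdot\nabla)U^{(j)}_\alpha=F^{(j)}_\alpha,\qquad
    F^{(j)}_\alpha\bydef[g^j]\Big(\cF_\alpha(U)+\cN_2(U)(0)\,\partial_gU_\alpha\Big).
  \end{equation}
  It is trivial for components with more than $j+1$ legs, and it forces
  $U^{(0)}_{1\mk}=1$ and $U^{(1)}_2=-1$. We solve the remaining
  equations in increasing order of $j$. For each $j$ we take the indices
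  in the order $j+1,j,\dots,2$ and then $(j+1)\mk,j\mk,\dots,1\mk$.

  In this order $F^{(j)}_\alpha$ involves only coefficients that are
  already known. For the terms in $\cN_\alpha(U)$ this follows from
  Lemma~\ref{lem:norms}(1). The coefficient $[g^j]\cN_2(U)(0)$ is
  determined by $U^{(j)}_3$, and it multiplies $U^{(1)}_\alpha$, which
  vanishes for $\alpha=3,4,\dots$. The coefficient
  $[g^j]\cN_{1\mk}(U)(0)$ is determined by $U^{(j)}_{2\mk}$, and it
  multiplies $U^{(0)}_\alpha$, which vanishes unless $\alpha=1\mk$.

  For marginal $\alpha$ the normalizations give $F_\alpha^{(j)}(0)=0$,
  and they require $U^{(j)}_\alpha(0)=0$. Integrating~\eqref{eq:Uj} along
  rays and using Lemma~\ref{lem:norms}(2), we find that the unique
  solution is
  \begin{equation*}
    U^{(j)}_\alpha=\int_0^\infty e^{-(j\eps+a_\alpha)t}\,T_tF^{(j)}_\alpha\,dt.
  \end{equation*}
  Derivatives in $\eps$ act on $\dot P$, act on earlier coefficients, or
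  produce powers of $t$. By induction they all exist and have bounded
  norm.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:formal}]
  First recall that at $n=-2$ every two-point diagram with at least one
  vertex and no insertion vanishes~\cite{BT}. Indeed, if its index factor
  is $f(n)\delta_{ab}$, then joining the external lines gives $nf(n)$.
  This is a polynomial combination of contractions of one
  vertex~\eqref{eq:vertex} with a pairing of its indices, and each such
  contraction equals $n(n+2)$.

  Resolve each vertex into its three pairings. A diagram then consists
  of open strands, which join the external lines in pairs, and closed
  strands, each of weight $n$. For a family $A$ of legs, sum the connected
  amputated diagrams with propagator $P_s-P_{s_0}$ whose open strands are
  the legs of $A$. The strand of a marked leg carries the insertion.
  Differentiating this sum in $s$ cuts one internal line, and there are
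  three cases. The line can lie on an open strand without disconnecting
  the diagram, lie on a closed strand, or disconnect the diagram. These
  give the three terms of~\eqref{eq:N}, with $\partial_sP_s$ in place of
  $\dot P$. The second has coefficient $n/2=-1$ because the new leg has
  two orientations. This is Polchinski's equation.

  Evaluate the sums at momenta $e^{-s}p$ and multiply by
  $e^{-a_\alpha s}$. The result solves
  $(\partial_s+a_\alpha+p\cdot\nabla)v_\alpha=\cN_\alpha(v)$, with
  initial data $v_2=-g_0e^{\eps s_0}$ and $v_{1\mk}=1$ at $s=s_0$, and
  all other components zero. Hence $[g_0]v_2=-e^{\eps s}$ and
  $[g_0^0]v_{1\mk}=1$. Every other non-zero coefficient is given by
  \begin{equation*}
    [g_0^j]v_\alpha(s)=\int_0^{s-s_0}e^{-a_\alpha t}\,
    T_t\,[g_0^j]\cN_\alpha(v(s-t))\,dt,
  \end{equation*}
  and has $j\eps+a_\alpha>0$. We induct in the order used in
  Lemma~\ref{lem:U}. For fixed $\eps>0$, dominated convergence shows that
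  $e^{-j\eps s}[g_0^j]v_\alpha(s)$ is bounded in norm and converges as
  $s_0\to-\infty$ to a limit independent of $s$. The limiting series
  $V(g_0)$ satisfies
  \begin{equation*}
    (\eps g_0\partial_{g_0}+a_\alpha+p\cdot\nabla)V_\alpha=\cN_\alpha(V),
    \qquad g=-V_2(0),\qquad\zeta=V_{1\mk}(0).
  \end{equation*}
  Divide the marked components by $\zeta$ and express $g_0$ in terms of
  $g$. This gives a series with the properties in Lemma~\ref{lem:U}, for
  which $\tilde\beta=\beta$ and $\tilde\kappa=\kappa$. Smoothness follows
  from that lemma. Finally, the one-loop diagrams give $g=g_0-3\sB
  g_0^2+\cdots$, see~\eqref{eq:diagrams}. So $\beta_2=-3\eps\sB\le-c$
  by~\eqref{eq:Pbounds}.
\end{proof}

\subsection{Bounded solutions of the flow equation}
\label{sec:bounded}

We now show that the formal series describes every actual solution of
the right size.

\begin{prop}
  \label{prop:bounded}
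  Let $v(s,p)$, $s\in\R$, be a $C^1$ solution of~\eqref{eq:flow}. Suppose
  that for all $s$, and for every component $\alpha$ with $k$ legs,
  \begin{equation}
    \label{eq:apriori}
    \|v_\alpha(s)\|\le C_k\eps^{k-1},\qquad v_{1\mk}(s,0)=1,\qquad
    g(s)\bydef-v_2(s,0)\ge c\eps.
  \end{equation}
  Then for every $N$ and all small enough $\eps$, uniformly in $s$,
  \begin{equation*}
    g(s)=\sum_{j=1}^Ne_j\eps^j+O(\eps^{N+1}),\qquad
    \cN_{1\mk}(v(s))(0)=\sum_{j=1}^Nc_j\eps^j+O(\eps^{N+1}).
  \end{equation*}
\end{prop}
\begin{proof}
  As $N$ is arbitrary, it is enough to obtain errors $O(\eps^N)$ for
  $N\ge2$. Let $\bar U$, $\bar\beta$ and $\bar\kappa$ be the truncations
  of $U$, $\beta$ and $\kappa$ at order $g^N$. Set
  \begin{equation*}
    R(s)\bydef v(s)-\bar U(g(s)),\qquad
    \rho_\alpha\bydef\sup_s\|R_\alpha(s)\|<\infty.
  \end{equation*}
  The components of $\bar U$ with $N+2$ legs vanish, so $\rho_{N+2}$ and
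  $\rho_{(N+2)\mk}$ are $O(\eps^{N+1})$. The flow equation at $p=0$ gives
  $g'=\eps g-\cN_2(v)(0)$. Since $\cN_2$ and $\cN_{1\mk}$ are linear,
  \begin{equation}
    \label{eq:gflow}
    g'=\bar\beta(g)+O(\rho_3),\qquad
    \cN_{1\mk}(v)(0)=\bar\kappa(g)+O(\rho_{2\mk}).
  \end{equation}
  Because $g=O(\eps)$, the truncations solve~\eqref{eq:U} up to an error
  of norm $O(\eps^{N+1})$. Therefore
  \begin{equation}
    \label{eq:R}
    (\partial_s+a_\alpha+p\cdot\nabla)R_\alpha
    =\cF_\alpha(v)-\cF_\alpha(\bar U)
    -\big(g'-\bar\beta(g)\big)\partial_g\bar U_\alpha+O(\eps^{N+1}).
  \end{equation}
  Call the right-hand side $E_\alpha(s)$. If $\alpha$ is marginal then
  $R_\alpha(s,0)=0$ for all $s$, and hence $E_\alpha(s,0)=0$.
  Integrating along characteristics gives
  \begin{equation*}
    R_\alpha(s)=e^{-a_\alpha t}T_tR_\alpha(s-t)
    +\int_0^te^{-a_\alpha u}T_uE_\alpha(s-u)\,du.
  \end{equation*}
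  Letting $t\to\infty$ and using Lemma~\ref{lem:norms}(2), we obtain
  $\rho_\alpha\le C\sup_s\|E_\alpha(s)\|$.

  Let $\rho$ be the largest of $\rho_2,\dots,\rho_{N+1}$. All unmarked
  components of $v$ and $\bar U$ are $O(\eps)$. Also
  $\partial_g\bar U_2=O(1)$, and $\partial_g\bar U_k=O(\eps)$ for
  $k\ge3$. So Lemma~\ref{lem:norms}(1) and~\eqref{eq:gflow} give
  \begin{equation}
    \label{eq:rho}
    \rho_k\le C(\rho_{k+1}+\eps\rho+\eps^{N+1}),\qquad2\le k\le N+1.
  \end{equation}
  By downward induction on $k$ we get $\rho\le C(\eps\rho+\eps^{N+1})$.
  Hence $\rho=O(\eps^{N+1})$ for small $\eps$.

  Now let $\rho^\mk$ be the largest of
  $\rho_{1\mk},\dots,\rho_{(N+1)\mk}$. In $E_{k\mk}$, the terms containing
  an unmarked component of $R$ or the factor $g'-\bar\beta(g)$ are
  $O(\eps^{N+1})$. The other terms coming from $\cN_{k\mk}$ are
  $O(\rho_{(k+1)\mk}+\eps\rho^\mk)$. The extra term in~\eqref{eq:a}
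  contributes $O(\eps\rho_{k\mk}+\eps^{k-1}\rho_{2\mk})$, which obeys the
  same bound both for $k=1$ and for $k\ge2$. So the analogue
  of~\eqref{eq:rho} holds, and $\rho^\mk=O(\eps^{N+1})$.

  It remains to locate $g$. Let $f(g)\bydef\bar\beta(g)/g=\eps+\beta_2g+\cdots$.
  Since $\beta_2(0)<0$, we have $f'\le-c$ on a fixed neighbourhood of $0$
  when $\eps$ is small, and $f$ has a unique zero $\bar g$ there. This
  zero is smooth in $\eps$, and its Taylor series agrees with $g_*$ up to
  $O(\eps^N)$. By~\eqref{eq:gflow} and $g\ge c\eps$,
  \begin{equation*}
    (\log g)'=f(g)+O(\eps^N).
  \end{equation*}
  Suppose that $g(s)>\bar g+C'\eps^N$ for some $s$, with $C'$ large. Then
  $(\log g)'\le-\eps^N$ at $s$ and at all earlier times, so $g$ leaves
  the range allowed by~\eqref{eq:apriori} as $s\to-\infty$. Similarly,
  $g(s)<\bar g-C'\eps^N$ would force $g\to0$ as $s\to-\infty$. Hence
  $g(s)=\bar g+O(\eps^N)$, and~\eqref{eq:gflow} gives
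  $\cN_{1\mk}(v)(0)=\bar\kappa(\bar g)+O(\eps^N)$.
\end{proof}

\subsection{Random walk estimates}
\label{sec:RW}

The rest of the proof constructs solutions
satisfying~\eqref{eq:apriori} from loop-erased random walk. Write
$J_r(\omega)$ for the product of $J_r$ over the steps of $\omega$. Then
$\P[\omega^r=\omega]=m_r\Lambda^{-|\omega|}J_r(\omega)$ for walks
$\omega$ from $0$. The Green function is
$G_r(x,y)\bydef\sum_{\omega\colon x\to y}\Lambda^{-|\omega|}J_r(\omega)$.
Its rescaled Fourier transform $P^{(r)}(p)\bydef r^{-\sigma}\hat G_r(p/r)$
is given by
\begin{equation}
  \label{eq:Pr}
  \frac1{P^{(r)}(p)}=r^\sigma m_r+r^\sigma\sum_xJ_r(x)\big(1-\cos(p\cdot x/r)\big).
\end{equation}
By~\eqref{eq:J} and convergence of Riemann sums, $P^{(r)}\to P$ locally
uniformly. For the same reason, for large $r$,
\begin{equation}
  \label{eq:variance}
  m_r\asymp r^{-\sigma},\qquad\sum_xJ_r(x)|x|^2\le Cr^{2-\sigma}.
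\end{equation}

Call a non-negative, translation invariant function $\phi$ of walks
\emph{subadditive} if it does not increase on passing to a sub-walk and
\begin{equation*}
  \phi(\omega_1,\dots,\omega_l)\le\phi(\omega_1,\dots,\omega_i)
  +\phi(\omega_{i+1},\dots,\omega_l)
\end{equation*}
whenever $J_r(\omega)>0$. The next lemma is a version of Khas'minskii's
argument.

\begin{lemma}
  \label{lem:subadd}
  If $\phi$ is subadditive, then
  $\E\phi(\omega^r)^j\le C_j(\E\phi(\omega^r))^j$ for all $j\ge1$.
\end{lemma}
\begin{proof}
  Let $u\bydef2\E\phi(\omega^r)$, so that $\P[\phi>u]\le\frac12$. Suppose
  that $\phi(\omega)>(k+1)u$, and let $i$ be the first index with
  $\phi(\omega_1,\dots,\omega_i)>u$. Then
  $\phi(\omega_i,\dots,\omega_l)>ku$. The Markov property at $i$ gives
  $\P[\phi>(k+1)u]\le\frac12\P[\phi>ku]$.
\end{proof}

For example, $2r+\diam\omega$ is subadditive. By Doob's inequality
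and~\eqref{eq:variance} its mean is $O(r)$. Hence, for large $r$,
\begin{equation}
  \label{eq:diam}
  \E(\diam\omega^r)^j\le C_jr^j.
\end{equation}

The next lemma is the source of the small parameter. Its lower bound is
the argument of~\cite[Proposition~5.2]{Cai}, and its upper bound is a
standard use of two-parameter martingales.

\begin{lemma}
  \label{lem:intersect}
  Let $\omega,\omega'$ be independent copies of $\omega^r$. For large $r$
  and all $j\ge1$,
  \begin{equation}
    \label{eq:intersect}
    \E|\omega-\omega'|^j\le C_j(\eps r^d)^j,\qquad
    \E|\LE(\omega)-\omega'|\ge c\eps r^d.
  \end{equation}
\end{lemma}
\begin{proof}
  Let $\sB_r\bydef\sum_xG_r(0,x)^2$. For $p\in[-\pi,\pi]^d$ we have
  \begin{equation*}
    1/\hat G_r(p)\ge\tfrac12\sum_xJ(x)(1-\cos(p\cdot x))\ge c_J|p|^\sigma,
  \end{equation*}
  and also $1/\hat G_r\ge m_r$. So $P^{(r)}(q)\le C_J(1+|q|)^{-\sigma}$
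  on $[-\pi r,\pi r]^d$. Since $2\sigma>d$, Parseval's identity and
  dominated convergence give $r^{-\eps}\sB_r\to\sB$.
  By~\eqref{eq:Pbounds}, $(m_r^2\sB_r)^{-1}\asymp\eps r^d$ for large $r$,
  with constants independent of $J$.

  Realize $\omega,\omega'$ by continuous-time walks $Y,Y'$ with jump
  rates $J_r$ and independent exponential lifetimes $\tau,\tau'$ of rate
  $m_r$. Set
  $I_x\bydef\int_0^\tau\int_0^{\tau'}1_{Y_t-Y'_{t'}=x}\,dt'\,dt$. By the
  Markov property and symmetry,
  \begin{equation*}
    \sum_x\E I_x=m_r^{-2},\qquad\sum_x\E I_x^2=4m_r^{-2}\sB_r.
  \end{equation*}
  Since $\E|\omega-\omega'|=\sum_x\P[I_x>0]$, the Cauchy--Schwarz
  inequality gives $\E|\omega-\omega'|\ge(4m_r^2\sB_r)^{-1}$. For
  independent killed Markov chains with the same transition
  probabilities, the probability that one meets the loop-erasure of the
  other is at least $2^{-8}$ times the probability that they
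  meet~\cite[Lemma~1.2 and Remark~1.3]{LPS}. This proves the lower bound
  in~\eqref{eq:intersect}.

  Let $I_x(t,t')$ be the conditional expectation of $I_x$ given the first
  walk up to time $t$ and the second up to time $t'$. If $I_x>0$, there
  are rational times $t<\tau$ and $t'<\tau'$ with $Y_t-Y'_{t'}=x$. At
  such times $I_x(t,t')\ge\sB_r$. Doob's inequality, applied once in each
  variable, gives $\E\sup I_x(t,t')^2\le16\E I_x^2$; this is Cairoli's
  inequality~\cite[Chapter~1]{Khoshnevisan}. Therefore
  \begin{equation*}
    \E|\omega-\omega'|\le16\,\sB_r^{-2}\sum_x\E I_x^2
    =\frac{64}{m_r^2\sB_r}\le C\eps r^d.
  \end{equation*}
  For the higher moments, apply Lemma~\ref{lem:subadd} first to
  $\omega\mapsto|\omega-\omega'|$ and then to
  $\omega'\mapsto\E\big[|\omega-\omega'|\bigm|\omega'\big]$.
\end{proof}

We also need a second moment bound for $|\LE(\omega^r)|$. The length of
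the loop-erasure is not subadditive, so we use
\begin{equation*}
  h(\omega)\bydef\max\{|\LE(\eta)|:\eta\text{ is a sub-walk of }\omega\}.
\end{equation*}
The loop-erasure of a walk $\eta$ followed by a walk $\eta'$ consists of
an initial segment of $\LE(\eta)$, followed by the loop-erasure of a
possibly empty final segment of $\eta'$. Hence $h$ is subadditive.

\begin{lemma}
  \label{lem:length}
  If $\eps$ is small enough, then $\E h(\omega^r)\le2L_r$ for large $r$.
  Consequently $\E|\LE(\omega^r)|^2\le CL_r^2$.
\end{lemma}
\begin{proof}
  Fix $b\ge4$. The walk $\omega^{br}$ consists of $K$ pieces
  $\eta_1,\dots,\eta_K$, which are translates of independent copies of
  $\omega^r$. They are joined by independent steps with distribution
  proportional to $J_{br}-J_r$. The number $K$ is an independent
  geometric variable with mean $m_r/m_{br}$, which tends to $b^\sigma$.

  Let $\mathcal B$ be the event that two different pieces meet. For large
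  $r$, a joining step takes any given value with probability at most
  $Cr^{-d}$. So by Lemma~\ref{lem:intersect} two given pieces meet with
  probability at most $C\eps$, and
  \begin{equation}
    \label{eq:bad}
    \P[\mathcal B]\le C\eps\,\E K^2\le C\eps b^4.
  \end{equation}
  Outside $\mathcal B$, loops are erased within each piece separately.
  Hence
  \begin{align*}
    h(\omega^{br})&\le\sum_i|\LE(\eta_i)|+2\max_ih(\eta_i)+1_{\mathcal B}\sum_ih(\eta_i),\\
    |\LE(\omega^{br})|&\ge\sum_i|\LE(\eta_i)|-1_{\mathcal B}\sum_ih(\eta_i).
  \end{align*}
  Set $x_r\bydef m_rL_r$ and $y_r\bydef m_r\E h(\omega^r)$, so that
  $x_r\le y_r\le\Lambda$. Bound the maximum by
  $(\sum_ih(\eta_i)^2)^{1/2}$ and take expectations. The Cauchy--Schwarz
  inequality and Lemma~\ref{lem:subadd} give
  \begin{equation*}
    y_{br}\le x_r+\delta y_r,\qquad x_{br}\ge x_r-\delta y_r,\qquad
    \delta=C(b^{-1/4}+\eps^{1/2}b^2).
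  \end{equation*}
  Choose $b$ large and then $\eps$ small, so that $\delta\le\frac16$ and
  $b^\eps<\frac32$. These inequalities hold for all $r$ beyond some $r_0$.

  If $y_r\le2x_r$, then $y_{br}\le\frac43x_r\le2x_{br}$. If $y_r>2x_r$,
  then $y_{br}\le\frac23y_r$. So if $r\in[r_0,br_0]$ and the claim fails
  at $b^jr$, then $x_{b^jr}\le\Lambda(2/3)^j$. On the other hand,
  Lemma~\ref{lem:intersect} gives
  \begin{equation*}
    c\eps r^d\le\E|\LE(\omega)-\omega'|\le L_r\Lambda/m_r,
  \end{equation*}
  and hence $x_r\ge c_{\eps,J}\,r^{-\eps}$ for all large $r$. Since
  $b^\eps<\frac32$, this bounds $j$. The second assertion follows from
  the first and Lemma~\ref{lem:subadd}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
  The step that ends $\omega^{2R}$ is longer than $2R$, so
  $(X_i)_{i<\tau_R}$ is an initial segment of $\omega^{2R}$. Hence
  $M_R\le\E h(\omega^{2R})\le2L_{2R}$.

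  For the lower bound let $r=2R/b$, and decompose $\omega^{2R}$ into
  pieces as above. The first piece is $\omega^r$. If $\diam\omega^r<R$
  and $\mathcal B$ does not occur, then $\LE(\omega^r)$ is an initial
  segment of $\LE((X_i)_{i<\tau_R})$. By~\eqref{eq:diam}, \eqref{eq:bad}
  and Lemma~\ref{lem:length},
  \begin{equation*}
    M_R\ge L_r\big(1-C(b^{-1}+\eps b^4)^{1/2}\big).
  \end{equation*}
  Take $b$ large and then $\eps$ small.
\end{proof}

\subsection{Correlation functions of loop-erased random walk}
\label{sec:correlations}

For a finite set $Q\subset\Z^d$, let $G_r[Q]$ be the matrix
$(G_r(x,y))_{x,y\in Q}$. The Green function of walks avoiding $Q$ is the
Schur complement
\begin{equation}
  \label{eq:Schur}
  G_r^Q=G_r-G_r(\cdot,Q)\,G_r[Q]^{-1}\,G_r(Q,\cdot).
\end{equation}
For a self-avoiding walk $\gamma$ disjoint from $Q$, the standard formula
for the law of a loop-erasure~\cite[Section~9.5]{LL} reads
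\begin{equation}
  \label{eq:LE}
  \begin{split}
  \sum_{\substack{\omega\cap Q=\emptyset\\ \LE(\omega)=\gamma}}
  \Lambda^{-|\omega|}J_r(\omega)
  &=J_r(\gamma)\prod_iG_r^{Q\cup\{\gamma_1,\dots,\gamma_{i-1}\}}(\gamma_i,\gamma_i)\\
  &=J_r(\gamma)\frac{\det G_r[Q\cup\gamma]}{\det G_r[Q]}.
  \end{split}
\end{equation}
On finite graphs, this is the identity that~\cite{HS} obtains from heaps
of cycles.

In position space a leg is a pair $(x,y)$ of vertices. For a family $A$
of legs $(x_1,y_1),\dots,(x_k,y_k)$ define
\begin{equation}
  \label{eq:Z}
  Z(A)\bydef\sum_{\gamma_1,\dots,\gamma_k}
  \det G_r[\gamma_1\cup\dots\cup\gamma_k]\prod_{i=1}^kJ_r(\gamma_i).
\end{equation}
The sum is over pairwise disjoint self-avoiding walks $\gamma_i\colon
x_i\to y_i$. If the $i$th leg is marked, we include a factor
$|\gamma_i|$. The \emph{connected correlation functions} $W$ are defined
recursively by
\begin{equation}
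  \label{eq:W}
  Z(A)=\sum_{\pi}\prod_{A'\in\pi}W(A'),
\end{equation}
where $\pi$ runs over the partitions of the family $A$.
By~\eqref{eq:LE}, $W=Z=G_r$ on a single unmarked leg.

Let $\hat W_\alpha$ be the Fourier transform of $W_\alpha$ with one point
fixed at the origin. It is a function of momenta summing to zero, and it
is real because $J$ is symmetric. With $r=e^s$, define
\begin{equation}
  \label{eq:v}
  v_k(s,p)\bydef\frac{r^{-a_k}\,\hat W_k(p/r)}{\prod_{i=1}^{2k}\hat G_r(p_i/r)},
  \qquad
  v_{k\mk}(s,p)\bydef\frac{r^{-a_{k\mk}}\,\hat W_{k\mk}(p/r)}{m_rL_r\prod_{i=1}^{2k}\hat G_r(p_i/r)},
\end{equation}
for $k\ge2$ and $k\ge1$, respectively.

\begin{lemma}
  \label{lem:bounds}
  If $\eps$ is small enough, then for large $s$ the
  functions~\eqref{eq:v} satisfy~\eqref{eq:apriori}, with $g(s)=g_r$.
  Their second derivatives in $p$ are bounded by $C_kw(p)$.
\end{lemma}
\begin{proof}
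  Order the legs with the marked one, if any, first.
  Applying~\eqref{eq:LE} to $\gamma_1,\dots,\gamma_k$ in turn gives the
  representation used by Fomin~\cite{Fomin},
  \begin{equation*}
    Z(A)=\sum_{\eta_i\colon x_i\to y_i}\ \prod_i\Lambda^{-|\eta_i|}J_r(\eta_i)
    \prod_{i<j}\big(1-1_{\LE(\eta_i)\cap\eta_j\ne\emptyset}\big).
  \end{equation*}
  Here the $\eta_i$ are unrestricted walks, and there is a factor
  $|\LE(\eta_1)|$ in the marked case. Expand the last product as a sum
  over graphs on $\{1,\dots,k\}$. By~\eqref{eq:W}, $W(A)$ is the
  contribution of the connected graphs. In particular,
  \begin{equation*}
    \hat W_{1\mk}(0)=L_r/m_r,\qquad
    \hat W_2(0)=-m_r^{-2}\,\E|\LE(\omega)-\omega'|.
  \end{equation*}
  As $\hat G_r(0)=1/m_r$, this gives $v_{1\mk}(s,0)=1$ and $g(s)=g_r$. By
  Lemma~\ref{lem:intersect}, $g_r\ge c\eps$.

  Every connected graph contains a spanning tree $\mathsf t$. Its term
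  vanishes unless $\eta_i$ meets $\eta_j$ for every edge $ij$ of
  $\mathsf t$. Fix $x_1=0$ and the shapes of the walks. This condition
  leaves $\prod_{ij\in\mathsf t}|\eta_i-\eta_j|$ choices of
  $x_2,\dots,x_k$, and all endpoints lie within distance
  $\sum_i\diam\eta_i$ of the origin. Writing $|A|_\infty$ for the largest
  norm of an endpoint, we obtain
  \begin{equation*}
    \sum_{A\colon x_1=0}\Big(1+\frac{|A|_\infty}r\Big)^2|W_k(A)|
    \le\frac{C_k}{m_r^k}\sum_{\mathsf t}
    \E\bigg[\Big(1+\sum_i\frac{\diam\eta_i}{r}\Big)^2
    \prod_{ij\in\mathsf t}|\eta_i-\eta_j|\bigg],
  \end{equation*}
  where the $\eta_i$ are now independent copies of $\omega^r$. H\"older's
  inequality, \eqref{eq:diam} and Lemma~\ref{lem:intersect} give
  \begin{equation}
    \label{eq:tree}
    \sum_{A\colon x_1=0}\Big(1+\frac{|A|_\infty}r\Big)^2|W_k(A)|
    \le C_k\,r^{k\sigma}(\eps r^d)^{k-1}.
  \end{equation}
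  By Lemma~\ref{lem:length}, the same bound holds for $W_{k\mk}$ with an
  extra factor $L_r$. These estimates control $\hat W_\alpha(p/r)$ and
  its first two derivatives in $p$. By~\eqref{eq:Pr}
  and~\eqref{eq:variance}, the function $1/\hat G_r(p_i/r)$ and its first
  two derivatives are bounded by $Cr^{-\sigma}(1+|p_i|)^2$. The powers of
  $r$ in~\eqref{eq:v} now cancel, by~\eqref{eq:a}.
\end{proof}

\begin{lemma}
  \label{lem:flow}
  Fix a small enough $\eps$. As $s\to\infty$, locally uniformly in $p$,
  \begin{equation}
    \label{eq:approx}
    \begin{split}
    (\partial_s+a_\alpha+p\cdot\nabla)v_\alpha&=\cF_\alpha(v)+o(1),\\
    \partial_s\log(m_rL_r)&=\cN_{1\mk}(v)(0)+o(1).
    \end{split}
  \end{equation}
\end{lemma}
\begin{proof}
  We first derive an exact equation. All sums below converge absolutely
  and locally uniformly in $r$, because $J_r$ has finite support and
  $|\omega^r|$ has a geometric tail. Let $\dot J\bydef\partial_sJ_r$.
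  Then $\partial_sG_r=G_r\dot JG_r$, so by~\eqref{eq:Schur}
  \begin{equation*}
    \partial_s\log\det G_r[Q]=\sum_{z,z'}\dot J(z-z')\big(G_r-G_r^Q\big)(z',z).
  \end{equation*}
  Now differentiate~\eqref{eq:Z}. When the derivative acts on a step
  $(z,z')$ of some $\gamma_i$, it splits $\gamma_i$ into two disjoint
  walks whose lengths add up to $|\gamma_i|$. When it acts on the
  determinant, \eqref{eq:LE} turns $G_r^Q(z',z)$ into an additional
  unmarked leg. With the convention for marks used in~\eqref{eq:N},
  \begin{equation*}
    \begin{split}
    \partial_sZ(A)=\sum_{z,z'}\dot J(z-z')\Big[&\sum_{\ell=(x,y)\in A}
    Z\big(A\setminus\ell,(x,z),(z',y)\big)\\
    &\quad+G_r(z',z)Z(A)-Z\big(A,(z',z)\big)\Big].
    \end{split}
  \end{equation*}
  By~\eqref{eq:W}, the left-hand side equals
  $\sum_{\emptyset\ne A'\subset A}\partial_sW(A')\,Z(A\setminus A')$. On
  the right-hand side, expand by~\eqref{eq:W} and single out the blocks
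  that contain the new legs. The partitions in which $(z',z)$ is a block
  by itself cancel $G_r(z',z)Z(A)$. Comparing the two sides, induction on
  the number of legs gives
  \begin{equation}
    \label{eq:exact}
    \begin{split}
    \partial_sW(A)=\sum_{z,z'}\dot J(z-z')\Big[&\sum_{\ell=(x,y)\in A}
    W\big(A\setminus\ell,(x,z),(z',y)\big)-W\big(A,(z',z)\big)\\
    +&\sum_{\ell=(x,y)\in A}\ \sum_{A_1\sqcup A_2=A\setminus\ell}
    W\big(A_1,(x,z)\big)W\big(A_2,(z',y)\big)\Big].
    \end{split}
  \end{equation}

  Take the Fourier transform of~\eqref{eq:exact}. The second line has
  $2k$ terms in which one factor is a single unmarked leg, one for each
  endpoint. They sum to $\hat W\sum_i\partial_s\log\hat G_r(p_i)$, and
  cancel the derivative of the factors $\hat G_r$ in~\eqref{eq:v}.

  For the other terms, \eqref{eq:J} gives $\dot
  J(x)=r^{-d-\sigma}(\theta(x/r)+o(1))$ uniformly in $x$, and $\dot J$ is
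  supported in $\{|x|\le2r\}$. In the second line of~\eqref{eq:exact} we
  use that the Fourier transform of $\dot J$ at $q/r$ is
  $r^{-\sigma}(\hat\theta(q)+o(1))$, locally uniformly in $q$. In the
  first line we replace $\dot J(x)$ by
  \begin{equation*}
    r^{-d-\sigma}\theta(x/r)=r^{-d-\sigma}\int\hat\theta(q)e^{iq\cdot x/r}\dq.
  \end{equation*}
  By~\eqref{eq:tree} and its marked version, the error in this
  replacement is $o(1)w(p)$ after the rescaling~\eqref{eq:v}. The main
  terms are those of~\eqref{eq:N}, with $\hat\theta\,(P^{(r)})^2$ in
  place of $\dot P=\hat\theta P^2$. Here the powers of $r$ match because
  $a_{k+1}=a_k+d-\sigma$ and $a_{k_1}+a_{k_2}+\sigma=a_{k_1+k_2-1}$, and
  likewise with a mark.

  The functions $P^{(r)}$ are uniformly bounded and converge to $P$. By
  Lemma~\ref{lem:bounds} and dominated convergence, we may replace
  $P^{(r)}$ by $P$ at a cost $o(1)$. This proves~\eqref{eq:approx} for
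  unmarked components. For marked components it gives
  \begin{equation*}
    \big(\partial_s+a_{k\mk}+p\cdot\nabla+\partial_s\log(m_rL_r)\big)v_{k\mk}
    =\cN_{k\mk}(v)+o(1).
  \end{equation*}
  The case $k=1$, $p=0$ is the second equation in~\eqref{eq:approx}.
  Substituting it back gives the first.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Fix a small $\eps$ and let $s_i\to\infty$. Consider the functions
  $v_\alpha(s_i+s,p)$. By Lemmas~\ref{lem:bounds} and~\ref{lem:flow},
  these functions, their derivatives in $s$, and their first two
  derivatives in $p$ are locally bounded, uniformly in large $i$. Along a
  subsequence, all components therefore converge locally uniformly in
  $(s,p)$. The bound on second derivatives implies that the gradients in
  $p$ converge as well.

  The limit $v^\infty$ satisfies~\eqref{eq:apriori} for all $s\in\R$.
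  Integrate~\eqref{eq:approx} in $s$ and use dominated convergence. This
  shows that $v^\infty$ is a $C^1$ solution of~\eqref{eq:flow}, so
  Proposition~\ref{prop:bounded} applies to it. Along the subsequence,
  with $r=e^{s_i}$,
  \begin{equation*}
    g_r\to-v^\infty_2(0,0),\qquad
    r\frac d{dr}\log(m_rL_r)\to\cN_{1\mk}(v^\infty(0))(0).
  \end{equation*}
  Since the sequence $(s_i)$ was arbitrary, the left-hand side
  of~\eqref{eq:main} has limit superior $O(\eps^{N+1})$ as $r\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:two-loop}}
\label{sec:two-loop}

This section is a computation in perturbation theory. Apart from $\sB$,
the only integral needed is
\begin{equation*}
  \sS\bydef\int P(q)^2\,(P*P)(q)\dq,\qquad
  (P*P)(q)\bydef\int P(k)P(q-k)\frac{dk}{(2\pi)^d}.
\end{equation*}
For other infrared cutoffs the next lemma is known from~\cite{FMN,BGHS}.

\begin{lemma}
  \label{lem:S}
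  Let $\Delta\bydef\sS/\sB^2-\frac12$. Then $\Delta=\frac14D_d\,\eps+O(\eps^2)$.
\end{lemma}
\begin{proof}
  Multiplying $P$ by a constant does not change $\Delta$, so we may take
  $\lambda_\sigma=1$. Then~\eqref{eq:Pbounds} gives
  \begin{equation}
    \label{eq:Papprox}
    P(k)=|k|^{-\sigma}+O(|k|^{-\sigma-1/4}),\qquad k\ne0.
  \end{equation}
  Let $\Omega\bydef2(4\pi)^{-d/2}/\Gamma(d/2)$ and
  $H(q)\bydef\int_{|k|>|q|}P(k)^2\,dk/(2\pi)^d$. Then
  $\sB=\Omega/\eps+O(1)$, and
  $H(q)=\Omega|q|^{-\eps}/\eps+O(|q|^{-1/4})$ for $|q|\ge1$. By symmetry,
  \begin{equation}
    \label{eq:Sdiff}
    \sS-\tfrac12\sB^2=\int P(q)^2\big[(P*P)(q)-H(q)\big]\dq.
  \end{equation}
  For $|q|\le1$, both terms in the bracket are $\sB+O(1)$. For $|q|\ge1$,
  \eqref{eq:Papprox} and the formula for the convolution of two Riesz
  kernels give $(P*P)(q)=\mathsf A|q|^{-\eps}+O(|q|^{-1/4})$, where
  \begin{equation*}
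    \mathsf A=\frac{\Gamma(\frac{d-\eps}4)^2\,\Gamma(\frac\eps2)}
    {(4\pi)^{d/2}\,\Gamma(\frac{d+\eps}4)^2\,\Gamma(\frac{d-\eps}2)}
    =\frac\Omega\eps+\frac{\Omega D_d}2+O(\eps).
  \end{equation*}
  The bracket in~\eqref{eq:Sdiff} is therefore
  $(\frac12\Omega D_d+O(\eps))|q|^{-\eps}+O(|q|^{-1/4})$. Since
  \begin{equation*}
    \int_{|q|\ge1}P(q)^2|q|^{-\eps}\dq=\frac{\Omega}{2\eps}+O(1),
  \end{equation*}
  we obtain $\sS-\frac12\sB^2=\Omega^2D_d/(4\eps)+O(1)$. Now divide by
  $\sB^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two-loop}]
  Summing over repeated indices,
  \begin{equation*}
    t_{abef}t_{efcd}=(n+4)\delta_{ab}\delta_{cd}+2\delta_{ac}\delta_{bd}+2\delta_{ad}\delta_{bc},
  \end{equation*}
  which equals $2t_{abcd}$ at $n=-2$. Also
  $\mathsf T_{ef}t_{efcd}=2\mathsf T_{cd}$ for every traceless symmetric
  matrix $\mathsf T$.

  Diagrams with a two-point subdiagram that does not contain the
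  insertion vanish. Through two loops, the remaining four-point diagrams
  are three bubbles $\sB$ with symmetry factor $\frac12$, three chains
  $\sB^2$ with factor $\frac14$, and six diagrams $\sS$ with factor
  $\frac12$. For the insertion there is one diagram of each kind, with
  the same factors; see~\cite[(2.8)--(2.9)]{BGHS}. By the two identities
  above, each loop contributes an index factor $2$. Hence
  \begin{equation}
    \label{eq:diagrams}
    \begin{split}
    g&=g_0-3\sB g_0^2+(3\sB^2+12\sS)g_0^3+\cdots,\\
    \zeta&=1-\sB g_0+(\sB^2+2\sS)g_0^2+\cdots.
    \end{split}
  \end{equation}
  In the variables $x=3\sB g_0$ and $u=3\sB g$ this reads
  \begin{equation*}
    u=x-x^2+(1+\tfrac43\Delta)x^3+\cdots,\qquad
    \log\zeta=-\tfrac13x+(\tfrac16+\tfrac29\Delta)x^2+\cdots.
  \end{equation*}
  Applying $\eps x\partial_x$ and expressing $x$ in terms of $u$ gives
  \begin{equation*}
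    \beta(g)/g=\eps\big(1-u+\tfrac83\Delta u^2\big)+O(g^3),\qquad
    \kappa(g)=\eps\big(-\tfrac13u+\tfrac49\Delta u^2\big)+O(g^3).
  \end{equation*}
  By Proposition~\ref{prop:formal}, the omitted terms have coefficients
  that are smooth at $\eps=0$, so they are $O(\eps^3)$ at $g=g_*$. Since
  $\Delta=O(\eps)$, the fixed point is $u_*=1+\frac83\Delta+O(\eps^2)$.
  Lemma~\ref{lem:S} now gives
  \begin{equation*}
    \kappa(g_*)=-\frac\eps3-\frac49\Delta\eps+O(\eps^3)
    =-\frac\eps3-D_d\frac{\eps^2}9+O(\eps^3).\qedhere
  \end{equation*}
\end{proof}

\end{document}
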